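\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\title[Curvature equations under barrier conditions]{Global $C^2$ estimates and closed solutions of curvature equations under barrier conditions alone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 35J60, 35B45}

\begin{document}

\begin{abstract}
We prove that the curvature equation $\sigma_k(\kappa(X))=f(X)$ has a closed embedded $k$-convex solution between any pair of strict barriers in $\R^{n+1}$ if $n-k\le4$, or if $n-k=5$ and $k\ge7$. No monotonicity of $f$ is assumed. The proof rests on a curvature estimate for stable solutions which uses neither convexity, starshapedness nor a $C^1$ bound. For $n-k\ge6$ we show that the existence statement is false.
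\end{abstract}

\maketitle

\section{Introduction}

We study closed hypersurfaces $M\subset\R^{n+1}$ of prescribed Weingarten curvature,
\begin{equation}\label{eq}
\sigma_k(\kappa(X))=f(X),\qquad X\in M.
\end{equation}
Here $f$ is a positive function, $\kappa=(\kappa_1,\dots,\kappa_n)$ is the vector of principal curvatures for the outer normal $\nu$, and $\sigma_k$ is the elementary symmetric polynomial of degree $k$. The equation is elliptic when $M$ is \emph{$k$-convex}, that is, when $\kappa$ lies in the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

The classical existence theory for (\ref{eq}) uses two conditions on $f$. The first is the barrier condition: for some $0<r_1<r_2$,
\begin{equation}\label{barrier}
f\ge\tbinom nk r_1^{-k}\ \text{ on }\ |X|=r_1,\qquad f\le\tbinom nk r_2^{-k}\ \text{ on }\ |X|=r_2 .
\end{equation}
The second is the monotonicity condition
\begin{equation}\label{mono}
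\frac{\p}{\p r}\big(r^kf\big)\le0,\qquad r=|X|.
\end{equation}
Under both conditions a starshaped solution was found by Bakelman--Kantor \cite{BK} and Treibergs--Wei \cite{TW} for $k=1$, by Oliker \cite{O} for $k=n$, and by Caffarelli--Nirenberg--Spruck \cite{CNS} for all $k$; see also \cite[Problem 59]{Yau}. Condition (\ref{mono}) supplies a $C^1$ bound for the radial graph, and the curvature estimate depends on that bound. The estimates of Guan--Ren--Wang \cite{GRW}, which allow $f$ to depend on $\nu$, are also for convex or uniformly starshaped solutions. So are their extensions by Ren--Wang \cite{RW1,RW2}, Yan \cite{Yan} and Yang \cite{Yang}. The recent interior estimate of Qiu--Yan \cite{QY} for $k=2$ is for graphs.

At both ends of the range of $k$, condition (\ref{mono}) can be dropped. For $k=n$ the solutions are convex, and barriers suffice by Delano\"e \cite{D} and Gerhardt \cite{G}. For $k=1$ one minimizes $|\p\Omega|-\int_\Omega f$ between the barriers. The minimizer is smooth if $n\le6$, and singular cones appear when $n\ge7$ \cite{Si,BDG}. For $1<k<n$ neither convexity nor the regularity theory of minimal boundaries is available. To our knowledge it has been open, for every such $k$, whether (\ref{barrier}) alone produces a solution.

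\medskip

We show that the answer is governed by $n-k$. Throughout, $2\le k\le n$. Our positive results hold when
\begin{equation}\label{range}
n-k\le4,\qquad\text{or}\qquad n-k=5\ \text{ and }\ k\ge7 .
\end{equation}
The first is a global curvature estimate in which stability replaces the $C^1$ bound. Let $h_{ij}$ be the second fundamental form and $\sigma_k^{ij}=\p\sigma_k/\p h_{ij}$.

\begin{defi}
A $k$-convex hypersurface $M$ is $A$-stable if, for all Lipschitz functions $\eta$ with compact support,
\begin{equation}\label{stable}
\int_M\sigma_k^{ij}h_{il}h_{lj}\,\eta^2\le\int_M\sigma_k^{ij}\eta_i\eta_j+A\int_M\eta^2 .
\end{equation}
\end{defi}

Solutions of (\ref{eq}) are the critical points of $\frac1k\int_{\p\Omega}\sigma_{k-1}-\int_\Omega f$. Those with nonnegative second variation are $A$-stable with $A=\sup|Df|$.

\begin{theo}\label{estimate}
Assume (\ref{range}). Let $A\ge1$, and let $f\in C^2(\bar B_A)$ satisfy $f\ge1/A$ and $\|f\|_{C^2}\le A$. Suppose $M\subset B_A$ is a smooth closed embedded $k$-convex solution of (\ref{eq}) which is $A$-stable. Then
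\[
\max_{X\in M,\ i=1,\dots,n}|\kappa_i(X)|\le C(n,k,A).
\]
\end{theo}

A version of this estimate in one more dimension gives our main result.

\begin{theo}\label{exist}
Assume (\ref{range}). Let $\Omega_-\Subset\Omega_+$ be smooth bounded domains in $\R^{n+1}$, and let $f\in C^2(\bar\Omega_+\setminus\Omega_-)$ be positive. Suppose that
\begin{enumerate}
\item $\p\Omega_+$ is $k$-convex and $\sigma_k(\kappa)>f$ on $\p\Omega_+$;
\item $\sigma_k(\kappa)<f$ at those points of $\p\Omega_-$ where $\kappa\in\Gamma_k$.
\end{enumerate}
Then there is an open set $\Omega$ with $\Omega_-\Subset\Omega\Subset\Omega_+$ whose boundary is a closed embedded $k$-convex solution of (\ref{eq}). It is of class $C^{3,\alpha}$ for all $\alpha<1$, and smooth if $f$ is smooth.
\end{theo}

For $k<n$ the barriers may be thin tubes around a closed curve, so the solution cannot in general be starshaped. For round barriers we obtain the following.

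\begin{coro}\label{round}
Assume (\ref{range}). If $f\in C^2(\bar B_{r_2}\setminus B_{r_1})$ is positive and satisfies (\ref{barrier}), then (\ref{eq}) has a closed connected embedded $k$-convex $C^{3,\alpha}$ solution in $\{r_1\le|X|\le r_2\}$ which encloses $B_{r_1}$.
\end{coro}

A restriction on $n-k$ is necessary, even for round barriers.

\begin{theo}\label{counter}
Let $k\ge2$ and $n-k\ge6$. There are $0<r_1<r_2$ and a positive $f\in C^\infty(\R^{n+1})$, satisfying (\ref{barrier}) with strict inequalities, such that no closed embedded $k$-convex $C^2$ solution of (\ref{eq}) encloses $B_{r_1}$.
\end{theo}

Thus, for $k\ge7$, barriers suffice if and only if $n-k\le5$. This is the same threshold as for minimal hypersurfaces. The only pairs that we leave undecided are the five with $n-k=5$ and $2\le k\le6$. We do not treat functions $f$ that depend on $\nu$.

\medskip

Several ingredients come from earlier work. We estimate the curvature of inscribed balls in place of $\kappa_1$. Its differential inequality is an elliptic form of those found for flows by Andrews \cite{A}, Andrews--Langford--McCoy \cite{ALM}, Brendle \cite{B} and Langford--Lynch \cite{LL}. We combine it with stability in the manner of Schoen--Simon--Yau \cite{SSY}. We approximate closed solutions by almost vertical graphs, following the treatment of trapped surfaces by Schoen--Yau \cite{SY}, Andersson--Metzger \cite{AM} and Eichmair \cite{E}. The examples are built on analogues of the Simons cone. For $k=2$, Barbosa--do Carmo \cite{BdC} studied the stability of such cones and found the critical dimension $n=8$.

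The main difficulty is the passage from an integral bound to a pointwise bound. The linearized operator is not uniformly elliptic, and no monotonicity formula is available. We use Morse theory to show that the hypersurface is locally almost convex. The equation then forces its normals to stay close to a $k$-dimensional subspace. The squared distance from the normal to this subspace, a relative of the tilt function of Schoen--Simon \cite{SS}, takes over the role played by the support function in \cite{CNS,GRW}.

\medskip

Section 2 contains the differential inequality and Section 3 the integral estimate. The local structure of stable solutions is described in Section 4. We prove Theorem \ref{estimate} in Section 5, Theorem \ref{exist} and Corollary \ref{round} in Section 6, and Theorem \ref{counter} in Section 7.

\section{The inscribed curvature}

In Sections 2--5 we work with hypersurfaces of dimension $N=n+1$ in $\R^{n+1}\times\R$. We write $X=(x,z)$, $e=(0,1)$ and $\nu=(\nu',v)$. The ambient derivative is $D$ and the tangential one is $\nabla$. In a principal frame with $\kappa_1\ge\dots\ge\kappa_N$, set
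\begin{gather*}
T^{ij}=\sigma_k^{ij},\qquad T(\xi)=T^{ij}\xi_i\xi_j,\qquad \cT=\sum_iT^{ii},\\
Q=\sum_iT^{ii}\kappa_i^2,\qquad S=\sigma_{k-1}\kappa_k^2 .
\end{gather*}
The function $\sigma_k^{1/k}$ is concave on $\Gamma_k$. The following facts about $\kappa\in\Gamma_k$ are standard (see \cite{LT1,W,RW2}); in them $c,C>0$ depend on $N,k$.
\begin{equation}\label{cone}
\begin{gathered}
0<T^{11}\le\dots\le T^{NN},\qquad \kappa_1T^{11}\ge c\sigma_k,\qquad T^{kk}\ge c\cT,\\
\cT=(N-k+1)\sigma_{k-1}\ge c\sigma_k^{1-1/k},\qquad \sigma_{k-1}\ge\kappa_1\cdots\kappa_{k-1},\\
|\kappa_i|\le C\kappa_k\ \ (i\ge k),\qquad \kappa_N\ge-\tfrac{N-k}{k}\kappa_1 .
\end{gathered}
\end{equation}

\begin{lemm}\label{algebra}
For $\kappa\in\Gamma_k$ we have $Q\le(k-1)\sigma_k\kappa_1+C_1S$, and $T^{ii}\kappa_i^2\ge cS$ for $1\le i\le k$. The constants depend only on $N,k$.
\end{lemm}

\begin{proof}
We have $Q=\sigma_1\sigma_k-(k+1)\sigma_{k+1}$ and $\sigma_1\le(k-1)\kappa_1+N\kappa_k$. By (\ref{cone}), $\kappa_k\sigma_k+|\sigma_{k+1}|\le CS$. This proves the first inequality.

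For the second, the case $i=k$ is in (\ref{cone}). Let $i<k$, and let $s_j$ be $\sigma_j$ of the vector $\kappa$ with $\kappa_i,\kappa_k$ removed. As in \cite{Yang}, Newton's inequality gives
\[
T^{ii}T^{kk}=s_{k-1}^2-s_ks_{k-2}+\sigma_ks_{k-2}\ge s_{k-1}^2/k .
\]
Hence
\[
\kappa_kT^{kk}=\kappa_iT^{ii}-(\kappa_i-\kappa_k)s_{k-1}\le(1+\sqrt k)\,\kappa_i\sqrt{T^{ii}T^{kk}},
\]
and so $T^{ii}\kappa_i^2\ge cT^{kk}\kappa_k^2$.
\end{proof}

Since $k<N$, by (\ref{cone}) there is $c_0=c_0(n,k)\in(0,\frac12]$ with $(1+c_0)T^{NN}\le(1-c_0)\cT$. Fix $A\ge1$ and put $\ell=\sqrt{(1+A^2)/c_0}$. Until the end of Section 5 we make the following assumptions in the slab $\{|z|<2\ell+10\}$.

\begin{itemize}
\item[(H1)] $\Sigma$ is the smooth embedded boundary, in the slab, of an open set $U\subset\{|x|<A\}$. It is $k$-convex for the outer normal.
\item[(H2)] $\sigma_k(\kappa)=f(X)$ on $\Sigma$, where $f\ge1/A$ and $\|f\|_{C^2}\le A$ on $\{|x|\le A\}$.
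\item[(H3)] $\Sigma$ is $A$-stable.
\item[(H4)] $v\ge0$. Hence, if $(x,z)\in\bar U$ and $z'<z$, then $(x,z')\in\bar U$.
\end{itemize}
We write $\Sigma_a=\Sigma\cap\{|z|\le a\}$. Constants $c,C$ now depend only on $n,k,A$.

The operator $L=T^{ij}\nabla_i\nabla_j$ has divergence form, and
\begin{equation}\label{LX}
LX=-kf\nu,\qquad L\nu=\nabla f-Q\nu .
\end{equation}
For $X\in\Sigma_{2\ell+7}$ define
\[
\mu(X)=\max\Big\{1,\ \sup_{Y\in\Sigma\setminus\{X\}}\frac{2\ip{X-Y}{\nu(X)}}{|X-Y|^2}\Big\},\qquad w=\log\mu .
\]
The open ball of radius $1/\mu$ centered at $X-\nu/\mu$ lies in $U$, and $\mu\ge\kappa_1$. In a chart in which $\Sigma$ is a graph, let $X,Y$ have coordinates $y$ and $y+t\omega$, $|\omega|=1$. By Taylor's formula the quotient above is smooth in $(y,t,\omega)$, also at $t=0$. So $\mu$ is locally a supremum of functions bounded in $C^2$, and is locally semiconvex. In particular it is twice differentiable almost everywhere, and the singular part of its Hessian is nonnegative.

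Put $\gamma_i=2$ if $\kappa_i\ge0$, and $\gamma_i=2\mu/(\mu-\kappa_i)$ if $\kappa_i<0$. By (\ref{cone}), $2k/N\le\gamma_i\le2$.

\begin{lemm}\label{jacobi}
Almost everywhere,
\begin{equation}\label{J}
Lw\ge\sum_i(\gamma_i-1)T^{ii}w_i^2-Q+kf\mu-C .
\end{equation}
\end{lemm}

\begin{proof}
At almost every point of $\{\mu=1\}$ the derivatives of $w$ vanish, and (\ref{J}) is clear. Let $\phi$ be a smooth function touching $\mu$ from above at a point $X$ where $\mu>1$. It suffices to show that $\phi_i=0$ whenever $\kappa_i=\mu$, and that
\begin{equation}\label{J1}
L\phi\ge\sum_{\kappa_i<\mu}\frac{2T^{ii}\phi_i^2}{\mu-\kappa_i}-Q\mu+kf\mu^2-C\mu .
\end{equation}

\noindent Case (A): $\mu>\kappa_1$. The supremum is attained at some $Y\ne X$. The function
\[
Z=\tfrac12\phi(X)|X-Y|^2-\ip{X-Y}{\nu(X)}
\]
on $\Sigma\times\Sigma$ has a local minimum $0$ at $(X,Y)$. Write $W=X-Y$, $d=|W|$ and $W_i=\ip{W}{e_i}$, so that $\ip W\nu=\mu d^2/2$. The reflection in $W^\perp$ takes $\nu$ to $\nu-\mu W=\nu(Y)$. So $\tilde e_i=e_i-2W_iW/d^2$ is an orthonormal frame at $Y$. Let $\tilde h$ be the second fundamental form at $Y$ in this frame. The equation $Z_{X_i}=0$ reads
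\[
\phi_i=-2(\mu-\kappa_i)W_i/d^2 .
\]
Using this and the Codazzi equation, we find
\begin{align*}
Z_{X_iX_i}&=\frac{d^2}2\Big(\phi_{ii}-\frac{2\phi_i^2}{\mu-\kappa_i}-\mu^2\kappa_i+\mu\kappa_i^2\Big)+\mu-\kappa_i-\ip{W}{\nabla h_{ii}},\\
Z_{X_iY_i}&=-(\mu-\kappa_i),\qquad Z_{Y_iY_i}=\mu-\tilde h_{ii}.
\end{align*}
Multiply $Z_{X_iX_i}+2Z_{X_iY_i}+Z_{Y_iY_i}\ge0$ by $T^{ii}$ and sum. Then (\ref{J1}) follows once we know that
\[
T^{ii}(\kappa_i-\tilde h_{ii})-\ip W{\nabla f}\le C\mu d^2 .
\]
Put $g=f^{1/k}$. By the concavity of $\sigma_k^{1/k}$, the left side is at most
\[
kf^{1-1/k}\big(g(X)-g(Y)-\ip{W}{Dg(X)}+\ip W\nu D_\nu g(X)\big)\le C\mu d^2 .
\]

\noindent Case (B): $\mu=\kappa_1=\dots=\kappa_m$, and $\kappa_i<\mu$ for $i>m$. Now $\phi$ touches $\kappa_1$ from above. By \cite[Lemma 5]{BCD}, $h_{pqi}=\delta_{pq}\phi_i$ for $p,q\le m$, and
\[
\phi_{ii}\ge h_{11ii}+2\sum_{p>m}\frac{h_{1pi}^2}{\mu-\kappa_p}.
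\]
For $i\le m$, let $Y(t)$ be the geodesic from $X$ in the direction $e_i$. Then $0\le Z(X,Y(t))=-\frac16h_{iii}t^3+O(t^4)$. Hence $\phi_i=h_{iii}=0$.

Differentiate the equation twice in the direction $e_1$. The concavity of $\sigma_k^{1/k}$ controls the terms $h_{pp1}h_{qq1}$. Keeping the off-diagonal terms $h_{1i1}^2=\phi_i^2$, we get
\[
T^{ii}h_{ii11}\ge-C\mu+2\sum_{i>m}\frac{T^{ii}-T^{11}}{\mu-\kappa_i}\phi_i^2 .
\]
Also $h_{11ii}=h_{ii11}+\mu^2\kappa_i-\mu\kappa_i^2$, and
\[
L\phi\ge T^{ii}h_{11ii}+2T^{11}\sum_{p>m}\frac{\phi_p^2}{\mu-\kappa_p}.
\]
These three relations give (\ref{J1}).
\end{proof}

\section{An integral estimate for stable solutions}

By (\ref{range}) we can fix $\beta$ and $\alpha\in(0,1)$ with
\begin{equation}\label{beta}
1<\beta<\tfrac73,\qquad(\beta-1)^2<\frac{2k}{n+1},\qquad n-k-1+\alpha\le2\beta .
\end{equation}
Indeed, take $\beta$ slightly larger than $1$, $\frac32$ or $2$ when $n-k\le3$, $n-k=4$ or $n-k=5$, respectively. This is the only use of (\ref{range}).

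Our cutoff function is
\[
\zeta=1+|x|^2-c_0(z-z_1)^2,\qquad|z_1|\le\ell+5 .
\]
On $\Sigma$ it is at least $\frac12$ where $|z-z_1|\le1$, and it is positive only where $|z-z_1|<\ell$. By (\ref{LX}) and the choice of $c_0$,
\begin{equation}\label{Lzeta}
L\zeta=2\cT-2(1+c_0)T(\nabla z)-kfD_\nu\zeta\ge2c_0\cT-kfD_\nu\zeta .
\end{equation}
So for $m\ge1$ the function $\theta=m\log\zeta$ satisfies
\begin{equation}\label{Ltheta}
L\theta\ge\frac m\zeta(2c_0\cT-C)-\frac1mT(\nabla\theta)\qquad\text{on }\{\zeta>0\}.
\end{equation}

\begin{lemm}\label{Lp}
We have $\displaystyle\int_{\Sigma_{\ell+6}}(Q+\cT)\mu^{2\beta}\le C$.
\end{lemm}

\begin{proof}
Integration by parts gives $\int\zeta_+L\zeta\le0$. By (\ref{Lzeta}),
\begin{equation}\label{area}
2c_0\int_\Sigma\zeta_+\cT\le k\int_\Sigma f\zeta_+D_\nu\zeta=k\int_U\Div(f\zeta_+D\zeta)\le C .
\end{equation}
Let $\eta=\mu^\beta\zeta_+^m=e^{\beta w+\theta}$ with $m\ge\beta+2$. Stability gives
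\begin{equation}\label{Ia}
\int\eta^2\Big\{Q-\sum_iT^{ii}(\beta w_i+\theta_i)^2-A\Big\}\le0 .
\end{equation}
Multiply (\ref{J}) and (\ref{Ltheta}) by $\eta^2$ and integrate by parts. The singular part of $Lw$ has the favorable sign, so
\begin{gather}
\int\eta^2\Big\{\sum_iT^{ii}\big[(2\beta+\gamma_i-1)w_i^2+2w_i\theta_i\big]-Q+kf\mu-C\Big\}\le0,\label{Ib}\\
\int\eta^2\Big\{\sum_iT^{ii}\big[2\beta w_i\theta_i+(2-\tfrac1m)\theta_i^2\big]+\frac m\zeta(2c_0\cT-C)\Big\}\le0 .\label{Ic}
\end{gather}
Add (\ref{Ia}), (\ref{Ib}) and (\ref{Ic}) with the weights $1+\epsilon$, $1$ and $\frac35$:
\begin{equation}\label{Id}
\int\eta^2\Big\{\epsilon Q+\frac{3m}{5\zeta}(2c_0\cT-C)+kf\mu-C+\sum_iT^{ii}q_i\Big\}\le0 .
\end{equation}
Here $q_i$ is a quadratic form in $(w_i,\theta_i)$. As $\epsilon\to0$ and $m\to\infty$, it tends to
\[
\big(\gamma_i-(\beta-1)^2\big)w_i^2+2\big(1-\tfrac25\beta\big)w_i\theta_i+\tfrac15\theta_i^2 .
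\]
By (\ref{beta}), the first coefficient has a positive lower bound. When $\gamma_i=2$, the determinant is $\frac15-(\frac35\beta-1)^2>0$. So we can fix $\epsilon$, $m$ and $\tau>0$ such that $q_i\ge0$ if $\kappa_i\ge-\tau\mu$, and $q_i\ge-C\theta_i^2$ in all cases. If $\kappa_i<-\tau\mu$, then $T^{ii}\le Q/(\tau\mu)^2$. Hence
\[
\sum_iT^{ii}q_i\ge-\frac{CQ}{(\mu\zeta)^2}\ge-\frac{C\cT}{\zeta^2}.
\]
Let $\Lambda$ be a large constant. Where $\mu\zeta\ge\Lambda$, the expression in braces in (\ref{Id}) is at least $c(Q+\cT)$. Where $\mu\zeta<\Lambda$, it is at least $c(Q+\cT)-C\cT/\zeta^2$, and $\eta^2/\zeta^2\le C\zeta$. With (\ref{area}) we get $\int(Q+\cT)\eta^2\le C$. Finitely many choices of $z_1$ cover $\Sigma_{\ell+6}$.
\end{proof}

\section{The local structure of stable solutions}

The exponent in Lemma \ref{Lp} is supercritical in dimension $n$, but it need not be so in dimension $n+1$. We therefore pass to a slice of $U$.

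For a compact set $E\subset\R^{n+1}$ with smooth boundary, let $\tilde\nu$ be the outer normal and $\tilde\kappa_i$ the principal curvatures of $\p E$. The map $\Phi(x,s)=x+s\tilde\nu(x)$ has Jacobian $J(x,s)=\prod_i|1+s\tilde\kappa_i|$. Put
\[
\mathcal N_t=\{(x,s)\in\p E\times(0,t]:\ \min_i\tilde\kappa_i(x)\le-1/t\}.
\]

\begin{lemm}\label{slice}
There are $a\in\R^{n+1}$ with $|a|\le1/A$, and $b\in[-\ell-3,-\ell-2]$, such that the hyperplane $z=\ip ax+b$ is transversal to $\Sigma$, and the set $E=\{x:(x,\ip ax+b)\in\bar U\}$ satisfies
\begin{equation}\label{small}
\int_{\mathcal N_t}J\le Ct^{n+1+\alpha}\qquad\text{for all }t>0 .
\end{equation}
\end{lemm}

\begin{proof}
Transversality holds for almost every $(a,b)$. Put $\lambda=|\nu'+va|$. At corresponding points of $\p E$ and $\Sigma$,
\begin{equation}\label{slicenormal}
\tilde\nu=\lambda^{-1}(\nu'+va),\qquad\tilde h(\xi,\xi)=\lambda^{-1}h(\hat\xi,\hat\xi),\qquad\hat\xi=(\xi,\ip a\xi).
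\end{equation}
By (\ref{cone}), the $i$th largest of the numbers $|\tilde\kappa_j|$ is at most $C\kappa_{\min(i,k)}/\lambda$, and $\min_j\tilde\kappa_j\ge-C\kappa_k/\lambda$. So on $\mathcal N_t$ we have $1\le Ct\kappa_k/\lambda$. By (\ref{cone}) and (\ref{beta}),
\[
J\le C\Big(\frac t\lambda\Big)^{n+\alpha}\sigma_{k-1}\kappa_k^{n-k+1+\alpha}\le C\Big(\frac t\lambda\Big)^{n+\alpha}(Q+\cT)\mu^{2\beta}.
\]
It remains to find $(a,b)$ for which
\[
I(a,b)=\int_{\Sigma\cap\{z=\ip ax+b\}}\lambda^{-n-\alpha}(Q+\cT)\mu^{2\beta}\le C .
\]
We have $|\nabla(z-\ip ax)|\le\sqrt2\,\lambda$. Also $\int_{|a|\le1}\lambda^{1-n-\alpha}\,da\le C$ for every unit vector $\nu$. Indeed, $\lambda\ge\frac12$ if $v\le\frac13$, and otherwise we change variables and use $n+\alpha-1<n+1$. The coarea formula and Lemma \ref{Lp} now give $\iint I\,da\,db\le C$.
\end{proof}

Fix this slice. It lies in $\{-\ell-4\le z\le-\ell-1\}$. By (H4), every point of $\bar U$ above it projects into $E$. For $x\in E$, let $E_t(x)$ be the component of $E\cap B_t(x)$ which contains $x$.

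The next lemma is a quantitative form of the classical theorem of Bunt and Motzkin that a closed set with unique nearest points is convex.

\begin{lemm}\label{almost}
There is a function $\omega$, depending only on $n,k,A$, with $\omega(s)\to0$ as $s\to0$, such that
\[
\ip{y-x}{\tilde\nu(x)}\le s\,\omega(s)\qquad\text{for all }x\in\p E,\ y\in E_s(x).
\]
\end{lemm}

\begin{proof}
Move the given boundary point to the origin and write $E_t=E_t(0)$. The function
\[
\Pi_t(p)=|p|^2-\dist(p,E_{10t})^2=\sup_{y\in E_{10t}}\big(2\ip py-|y|^2\big)
\]
is nonnegative and $20t$-Lipschitz. Let $\rho=\rho(t)=\Lambda t^{\alpha/(n+1)}$, where $\Lambda$ is a large constant, and let $t$ be small.

\smallskip
\noindent{\bf Claim.} \emph{If $\big||p|-t\big|\le t/10$ and $\Pi_t(p)\le20\rho t^2$, then there is $p'$ with}
\[
\Pi_{2t}(p')\le20\rho\,(2t)^2,\qquad|p'-2p|\le12\sqrt\rho\,t .
\]

Let $m_1(q)$ and $m_0(q)$ be the numbers of preimages of $q$ under $\Phi$ in $\mathcal N_{40t}$ and in
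\[
\mathcal P=\big((\p E\cap E_{10t})\times(0,4t]\big)\setminus\mathcal N_{40t},
\]
respectively. By (\ref{small}), $\int m_1\le Ct^{n+1+\alpha}$. For $q$ outside a null set $\mathcal Z\supset\p E$, the function $|y-q|^2$ is a Morse function on $\p E$. We apply Morse theory on the manifold with boundary $E$ (see \cite{La}). The sublevel sets of $|y-q|^2$ change their homotopy type only at the point $q$, if $q\in E$, and at the boundary points $x$ with $q=\Phi(x,s)$, $s>0$. At such an $x$ a cell is attached, whose dimension is the number of negative factors $1+s\tilde\kappa_i$. So on each component of $E\cap B_{40t}(q)$ the function has at most $1+m_1(q)$ local minima.

If $m_0(q)\ge1$, then $|q|\le14t$, and one of these components contains $E_{20t}$. Each preimage in $\mathcal P$ gives a local minimum in it. Hence, for $q\notin\mathcal Z$,
\begin{itemize}
\item[(i)] $m_0(q)\le1+m_1(q)$;
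\item[(ii)] if $m_1(q)=0$ and $q=\Phi(x,s)$ with $(x,s)\in\mathcal P$, then $x$ is the point of $E_{20t}$ nearest to $q$.
\end{itemize}
Put $\mathcal B=\mathcal Z\cup\{m_1\ge1\}$. By (i), $\int_{\mathcal B}m_0\le2\int m_1$.

Each $q\in B_{\rho t}(p)$ has a nearest point $x$ in $E_{10t}$, and $q=\Phi(x,s)$ with $0<s\le2t$. Either $(x,s)\in\mathcal N_{40t}$, or else $(x,2s)\in\mathcal P$ and $J(x,s)\le2^nJ(x,2s)$. By the area formula, the set of $q$ for which $(x,s)\in\mathcal N_{40t}$ or $\Phi(x,2s)\in\mathcal B$ has measure at most
\[
\int m_1+2^n\int_{\mathcal B}m_0\le Ct^{n+1+\alpha}.
\]
For large $\Lambda$ this is less than $|B_{\rho t}|$. Choose $q$ outside this set, and put $p'=\Phi(x,2s)=2q-x$. By (ii),
\[
0\le\Pi_{2t}(p')=2\ip{p'}x-|x|^2=2\Pi_t(q)-|x|^2\le80\rho t^2-|x|^2 .
\]
This bounds both $\Pi_{2t}(p')$ and $|x|$, and proves the claim.

\smallskip
Let $t_i=2^{-i}t$. Since $\p E$ is smooth, $\Pi_{t_i}(t_i\tilde\nu(0))=0$ for large $i$. Start from this point and apply the claim repeatedly. The step from $t_i$ to $t_{i-1}$ moves the normalized point $p/t_i$ by at most $6\sqrt{\rho(t_i)}$. These displacements add up to at most $C\sqrt{\rho(t)}$. So the hypotheses of the claim persist, provided $t$ is less than a constant depending on $n,k,A$. We arrive at a point $p$ with
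\[
\Pi_t(p)\le20\rho t^2,\qquad|p-t\tilde\nu(0)|\le C\sqrt\rho\,t .
\]
For $y\in E_t$ this gives $\ip y{\tilde\nu(0)}\le|y|^2/(2t)+C\sqrt\rho\,t$. If $s=t\rho^{1/4}$ and $y\in E_s$, the right side is at most $Cs\rho^{1/4}$.
\end{proof}

Call a subset of $E$ \emph{persistent} if it contains a point $x_0$ with $(x_0,-\ell)\in\bar U$.

\begin{lemm}\label{tilt}
For each $\delta\in(0,1)$ there is $r=r(\delta,n,k,A)>0$ with the following property. Let $E'$ be a persistent component of the intersection of $E$ with an open ball of radius $r$. Then the normals $\tilde\nu$ on $\p E\cap E'$ all lie within distance $\delta$ of one $k$-dimensional subspace of $\R^{n+1}$.
\end{lemm}

\begin{proof}
Suppose not. Then we can choose successively normals $\tilde\nu_0,\dots,\tilde\nu_k$ at points of $\p E\cap E'$, each at distance more than $\delta$ from the span of the preceding ones. Let $V\subset\R^{n+1}\times\{0\}$ be their span, and write $Y=Y'+Y''\in V\oplus V^\perp$ for $Y\in\R^{N+1}$. There is $c_\delta>0$ with $\sum_j|\ip Y{\tilde\nu_j}|\ge c_\delta|Y'|$.

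Take $X_0=(x_0,-\ell)\in\bar U$ with $x_0\in E'$, and put $t=\sqrt r$. The set
\[
\mathcal C=\{(x,z)\in\bar U\cap\bar B_t(X_0):\ x\in E_{2t}(x_0)\}
\]
is open and closed in $\bar U\cap\bar B_t(X_0)$. For $x\in E'$ we have $|x-x_0|\le2t^2$ and $E_{2t}(x_0)\subset E_{3t}(x)$. So Lemma \ref{almost} gives $\ip Y{\tilde\nu_j}\le o(t)$ whenever $X_0+Y\in\mathcal C$. With $\xi=\sum_j\tilde\nu_j$, it follows that $\ip Y\xi\le-c_\delta|Y'|+o(t)$.

Fix $\tau=\tau(n,k)\in(0,1)$ such that the vector $\kappa^*\in\R^N$ with $k$ entries $1$ and $N-k$ entries $-\tau$ lies in $\Gamma_k$. Consider
\[
\phi(X_0+Y)=\ip Y\xi+\frac{c_\delta}{2t}\big(|Y'|^2-\tau|Y''|^2\big).
\]
We have $\phi(X_0)=0$, while $\phi\le-\frac12c_\delta\tau t+o(t)<0$ on $\mathcal C\cap\p B_t(X_0)$. So $\phi$ has a local maximum over $\bar U$. This point is on $\Sigma$, because $D^2\phi$ has a positive eigenvalue. There $|D\phi|\,h\ge D^2\phi$ on the tangent space, and $|D\phi|\le C$. Since $\dim V=k+1$, the interlacing of eigenvalues gives $|D\phi|\,\kappa_i\ge c_\delta\kappa_i^*/t$ for all $i$. Hence $f=\sigma_k(\kappa)\ge c\,(c_\delta/t)^k$. This is impossible for small $t$.
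\end{proof}

\section{A global $C^2$ estimate for stable hypersurfaces}

The next theorem contains Theorem \ref{estimate}, and is also the estimate needed for existence.

\begin{theo}\label{main}
Assume (\ref{range}) and (H1)--(H4). There are a constant $C_0\ge4$ and a function $\omega_0$, both depending only on $n,k,A$, with $\omega_0(\varepsilon)\to\omega_0(0)=0$ as $\varepsilon\to0$, such that
\[
\operatorname{Area}\big(\Sigma_1\cap\{\mu>C_0\}\big)\le\omega_0(\varepsilon),\qquad\varepsilon=\int_\Sigma v .
\]
\end{theo}

\begin{proof}
\emph{Step 1: the tilt function.} The number $\delta$ will be fixed in Step 3 in terms of $n,k,A$. Take $r$ from Lemma \ref{tilt}. Choose finitely many smooth functions $\chi_j(x)$, supported in open balls $B^j$ of radius $r$, with $\sum\chi_j^2=1$ on $\bar B_A$. Let $\Sigma^+$ be the part of $\Sigma$ on or above the slice.

Let $X=(x,z)\in\Sigma^+$ with $x\in B^j$, and let $E'$ be the component of $E\cap B^j$ containing $x$. If $E'$ is persistent, let $V$ be the subspace assigned to it by Lemma \ref{tilt}, and let $\pi_j(X)$ be the orthogonal projection of $\R^{N+1}$ onto $(V\times\{0\})^\perp$. Otherwise let $\pi_j(X)=0$. The maps $\pi_j$ are locally constant. By (H4) they have rank $N+1-k$ where $z\ge-\ell$. Define
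\[
\psi=\sum_j\chi_j^2\,|\pi_j\nu|^2 .
\]
This is a smooth function on $\Sigma^+$ with values in $[0,1]$.

For a constant projection $\pi$ of rank $N+1-k$, taking the trace gives $\sum_{i\le k}|\pi e_i|^2\ge1-|\pi\nu|^2$. By (\ref{LX}) and Lemma \ref{algebra},
\[
L|\pi\nu|^2\ge2\sum_iT^{ii}\kappa_i^2|\pi e_i|^2-2Q|\pi\nu|^2-C\ge c_1S-CQ|\pi\nu|^2-C .
\]
The terms of $L\psi$ with derivatives of $\chi_j$ are bounded by $C_\delta(\sqrt{Q\cT}+\cT)$. So on $\Sigma_\ell$,
\begin{equation}\label{Lpsi}
L\psi\ge c_1S-C(\psi+\delta^2)Q-C_\delta\cT,\qquad T(\nabla\psi)\le8\psi Q+C_\delta\cT ,
\end{equation}
where $c_1$ and $C$ do not depend on $\delta$.

\smallskip
\emph{Step 2: the tilt is small in measure.} Write $o(1)$ for quantities which tend to zero with $\varepsilon$, uniformly for fixed $n,k,A,\delta$, and vanish if $\varepsilon=0$. Since $\beta>1$, Lemma \ref{Lp} gives, for $0\le g\le1$ and any $\Lambda\ge1$,
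\begin{equation}\label{UI}
\int_{\Sigma_{\ell+6}}g\,(Q+\cT)\mu^2\le C\Lambda^{k+3}\int_{\Sigma_{\ell+6}}g+C\Lambda^{2-2\beta}.
\end{equation}
So the left side is $o(1)$ whenever $\int g=o(1)$. This applies to $g=v$.

By (\ref{LX}), $Lv^2\ge2T(\nabla v)-2Qv^2-Cv$. Integrating against a cutoff function of $z$, we get $\int_{\Sigma_{\ell+4}}T(\nabla v)=o(1)$. By (\ref{cone}), $|\nabla v|^2\le C\mu\,T(\nabla v)$. Therefore
\begin{equation}\label{vsmall}
\int_{\Sigma_{\ell+4}}\big(\mu v+|\nabla v|\big)=o(1).
\end{equation}

On the slice, (\ref{slicenormal}) and Lemma \ref{tilt} give $|\pi_j\nu|\le2\delta+2v$. So the function
\[
\varphi=(\psi-8\delta^2-8v)_+
\]
vanishes there. Let $e^\top=e-v\nu$. We have $\Div_\Sigma e^\top=-\sigma_1v$. The derivatives of $z$, $x$ and $\nu$ along $e^\top$ are $1-v^2$, $-v\nu'$ and $\nabla v$. Hence $|\ip{e^\top}{\nabla\varphi}|\le C_\delta(v+|\nabla v|)$. Apply the divergence theorem on $\Sigma^+$ to $(\ell-z)_+\varphi\,e^\top$. By (\ref{vsmall}) we obtain $\int_{\Sigma_\ell}\varphi\,(1-v^2)=o(1)$, and so $\int_{\Sigma_\ell}\varphi=o(1)$. By (\ref{UI}),
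\begin{equation}\label{error}
\int_{\Sigma_\ell}(\varphi+v)\,Q\mu^2=o(1).
\end{equation}

\smallskip
\emph{Step 3: the test function.} Take $z_1=0$ in $\zeta$. On $\{\zeta>0\}$ consider
\[
G=w+K\psi+\theta,\qquad\theta=m\log\zeta,\qquad K\ge1,\quad m\ge9 .
\]
We have $w_i+\theta_i=G_i-K\psi_i$. If $\kappa_i\ge-\mu/2$, then $\gamma_i\ge\frac43$, and
\[
(\gamma_i-1)w_i^2-\tfrac1m\theta_i^2\ge\tfrac13w_i^2-\tfrac19\theta_i^2\ge-\tfrac13\big(G_i^2+K^2\psi_i^2\big).
\]
If $\kappa_i<-\mu/2$, then $T^{ii}\le4Q/\mu^2$, and
\[
(\gamma_i-1)w_i^2-\tfrac1m\theta_i^2\ge-2G_i^2-4K^2\psi_i^2-5\theta_i^2 .
\]
Combining (\ref{J}), (\ref{Ltheta}) and (\ref{Lpsi}), we get almost everywhere
\begin{align*}
LG+2T(\nabla G)\ge{}&\big(kf\mu+Kc_1S-Q\big)-CK^2(\delta^2+\varphi+v)Q-K^2C_\delta\cT\\
&+\frac m\zeta(2c_0\cT-C)-\frac{Cm^2Q}{(\mu\zeta)^2}.
\end{align*}
We choose the constants in order. By Lemma \ref{algebra}, we can fix $K$ so that the first bracket is at least $f\mu+S$, which is at least $c_2(Q+\mu)$. Next fix $\delta$ with $CK^2\delta^2\le c_2/2$. Then fix $m$ with $2c_0m\ge(1+A^2)K^2C_\delta$. Finally, $\mu\zeta\ge e^{G-K}(1+A^2)^{1-m}$, so $\mu\zeta$ is large where $G$ is large. Hence there is a constant $G_0\ge0$ such that
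\[
LG+2T(\nabla G)\ge1-C(\varphi+v)Q\qquad\text{a.e. on }\{G>G_0\}.
\]

The function $(e^{2G}-e^{2G_0})_+$ is semiconvex and has compact support. So the integral of the absolutely continuous part of $L(e^{2G}-e^{2G_0})_+$ is at most zero. Since $e^{2G}\le C\mu^2$, this gives
\[
\int_{\{G>G_0\}}e^{2G}\le C\int_{\Sigma_\ell}(\varphi+v)Q\mu^2=o(1)
\]
by (\ref{error}). On $\Sigma_1$ we have $G\ge\log\mu-m\log2$. The theorem follows with $C_0=2^me^{G_0}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{estimate}.} The cylinder $\Sigma=M\times\R$ satisfies (H1)--(H4) with $v=0$. By Theorem \ref{main} and the continuity of $\mu$, we have $\kappa_1\le\mu\le C_0$. The lower bound for the principal curvatures follows from $\sigma_1>0$. \qed

\section{The prescribed curvature equation}

We use the following solution of the Dirichlet problem, due to Ivochkina \cite{I} and Lin--Trudinger \cite[Theorem 1.1]{LT2}. In its statement, convex functions have graphs of positive curvature.

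\begin{theo}\label{dirichlet}
Let $1\le k<N$, and let $\mathcal O\subset\R^N$ be a smooth bounded domain with $k$-convex boundary. Let $\Psi\in C^\infty(\bar{\mathcal O}\times\R)$ satisfy $\Psi>0$, $\Psi_u\ge0$, and $\Psi(\cdot,0)<\sigma_k(\kappa[\p\mathcal O])$ on $\p\mathcal O$. Suppose the equation $\sigma_k(\kappa[u])=\Psi(x,u)$ has a subsolution in $C^\infty(\bar{\mathcal O})$ with $k$-convex graph. Then it has a solution $u\in C^\infty(\bar{\mathcal O})$ with $k$-convex graph and $u=0$ on $\p\mathcal O$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{exist}.}
\emph{Step 1: approximate solutions.} Let $s$ be the signed distance to $\p\Omega_-$, positive inside. Choose $\tau>0$ so that the level sets of $s$ in $\{|s|\le2\tau\}$ are smooth, lie in $\Omega_+$, and satisfy condition (2), after $f$ has been extended to a positive $C^2$ function on $\R^{n+1}$. Increase $f$ inside $\Omega_-$ so that
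\begin{equation}\label{large}
f>2\tbinom Nk\tau^{-k}\qquad\text{on }\{s\ge\tau\}.
\end{equation}
Take smooth $f_j\to f$ in $C^2_{\rm loc}$. For large $j$ we look for $u_j$, with $u_j=-j$ on $\p\Omega_+$, whose graph $\Sigma^j$ is $k$-convex for the outer normal of $U_j=\{(x,z):x\in\Omega_+,\ z<u_j(x)\}$ and satisfies
\[
\sigma_k(\kappa)=\hat f_j(x,z):=f_j(x)\,e^{-z/j^2}.
\]
Theorem \ref{dirichlet}, applied to $-j-u_j$, provides such a function. Its hypothesis on the boundary follows from condition (1). A cap of a large sphere, placed where $z$ is very large, is a subsolution.

We claim that $u_j\ge j$ on $\Omega_-$. Since $\sigma_1>0$, we have $u_j\ge-j$. If $s(x)\ge2\tau$, raise a ball of radius $\tau$ along the vertical line over $x$, from far below up to height $3j$. By (\ref{large}) it cannot touch $\Sigma^j$. So $u_j\ge3j$ on $\{s\ge2\tau\}$. Thus $u_j\ge j(1+s/\tau)$ on the boundary of $\{|s|\le2\tau\}$. If this inequality failed inside, a vertical translate of the graph of $j(1+s/\tau)$ would touch $\Sigma^j$ from below, at a height at most $3j$. There that graph would be $k$-convex, with $\sigma_k\ge f_je^{-3/j}$. Its principal curvatures are $0$ and those of a level set of $s$, multiplied by a common factor in $(0,1)$. For large $j$ this contradicts the choice of $\tau$, and the claim follows.

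On $\Sigma^j$ we have $v>0$. By (\ref{LX}),
\[
Lv+Qv=\p_z\hat f_j-vD_\nu\hat f_j\le Av
\]
with $A$ independent of $j$. Multiplying by $\eta^2/v$ and integrating, we see that $\Sigma^j$ is $A$-stable. Enlarge $A$ so that the bounds in (H1) and (H2) hold for $|z|<j$. Since $\int_{\Sigma^j}v=|\Omega_+|$, there is a slab of height $4\ell+20$ in $\{|z|<j\}$ on which $\int v\le C/j$. Translate $U_j$ vertically so that this slab is centered at $z=0$. Then (H1)--(H4) hold, the right sides converge to $f(x)$, and Theorem \ref{main} gives
\begin{equation}\label{bad}
\operatorname{Area}(\mathcal B_j)\to0,\qquad\mathcal B_j=\Sigma^j\cap\{|z|\le1,\ \mu>C_0\}.
\end{equation}

\smallskip
\emph{Step 2: the limit set.} Put $\varrho=1/C_0$. Let $Z_j$ be the closed set of centers of the open balls of radius $\varrho$ contained in $U_j$. After passing to a subsequence, $\dist(\cdot,Z_j)\to\dist(\cdot,Z)$ locally uniformly, for a closed set $Z$. Put
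\[
F_j=\{\dist(\cdot,Z_j)\le\varrho\}\subset\bar U_j,\qquad F=\{\dist(\cdot,Z)\le\varrho\}.
\]
From now on we work in $\{|z|<\frac12\}$. A point of $U_j\setminus F_j$ has the form $Y-t\nu(Y)$, where $Y$ is a nearest point of $\Sigma^j$ and $t<\varrho$. We must have $Y\in\mathcal B_j$, since otherwise $Y-\varrho\nu\in Z_j$. The factors $1-t\kappa_i$ are nonnegative, and their product is at most $1$ because $\sigma_1>0$. By (\ref{bad}),
\begin{equation}\label{vol}
|U_j\setminus F_j|\le\varrho\operatorname{Area}(\mathcal B_j)\to0 .
\end{equation}
The set $\{\dist(\cdot,Z)=\varrho\}$ has measure zero, so $U_j\to F$ in measure. Since $\int v\to0$, the indicator function of $F$ has zero distributional derivative in $z$. By Step 1, $F$ lies between the cylinders over $\bar\Omega_-$ and $\bar\Omega_+$.

\smallskip
\emph{Step 3: each $X_0\in\p F$ has only one nearest point in $Z$.} Otherwise $X_0$ lies on two distinct spheres of radius $\varrho$ with centers in $Z$. Both balls lie over $\bar\Omega_+$, so $X_0$ lies over the open set $\Omega_+$. Choose orthonormal coordinates $Y=(y_1,\dots,y_{N+1})$ centered at $X_0$, in which the two outer normals at $X_0$ are $\xi\pm\lambda e_1$ with $\lambda>0$ and $\xi\perp e_1$.

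Take an $N$-dimensional catenoid with axis parallel to $e_1$, whose neck sphere passes through $0$ and lies in $\{y_1=0,\ \ip Y\xi\le0\}$. On it $\ip Y\xi\le O(y_1^2)$. So a thin band $|y_1|\le\epsilon$ of the catenoid has its boundary in $\{\ip Y\xi<\lambda|y_1|\}$. This set is the union of the open tangent half-spaces of the two balls. After a dilation, the band $\mathcal S$ lies over $\Omega_+$, and $\p\mathcal S$ lies in the union of the two open balls.

For large $j$, the boundaries of all small translates of $\mathcal S$ then lie in $U_j$. So do these translates themselves. Indeed, $z-u_j(x)$ has no interior maximum on a minimal hypersurface, because $\sigma_1>0$ on $\Sigma^j$. Thus a fixed neighborhood of $X_0$ lies in $U_j$ for all large $j$, and hence in $F$. This contradicts $X_0\in\p F$.

\smallskip
\emph{Step 4: the equation.} Fix $X_0\in\p F$. By Step 3, all balls of $F$ or $F_j$ which come close to $X_0$ have nearly the same center, if $j$ is large. So in a small coordinate cylinder about $X_0$, the sets $F$ and $F_j$ are subgraphs of functions $g$ and $g_j$ of $y\in\R^N$. These functions are suprema of spherical caps of small slope. They are uniformly Lipschitz and uniformly semiconvex, and $g_j\to g$ uniformly.

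Suppose $(y,g_j(y))\notin\Sigma^j$, and follow the last coordinate line upward from this point. Either it stays in $U_j\setminus F_j$ for a definite length, or it meets $\Sigma^j\setminus F_j\subset\mathcal B_j$. By (\ref{bad}) and (\ref{vol}), the measure of the set of such $y$ tends to zero. At the other points $\Sigma^j$ is tangent to one of the caps, so it is locally a smooth graph. At almost all of them this graph agrees with $g_j$ to second order. Thus, outside a set whose measure tends to zero, the graph of $g_j$ is $k$-convex and satisfies the equation of $\Sigma^j$.

Let a smooth function $\phi$ touch $g$ strictly from above at $y_0$. Given $\epsilon>0$, consider the points of $B_\epsilon(y_0)$ at which $g_j-\phi$, plus some linear function of slope at most $\epsilon$, has a local maximum. By Jensen's lemma \cite[Lemma A.3]{CIL} and its proof, their measure has a positive lower bound independent of large $j$. So $g_j$ satisfies the equation at one of them. Letting $j\to\infty$ and $\epsilon\to0$, we find that the graph of $\phi$ has $\sigma_k\le f$ at $y_0$, if it is $k$-convex there.

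Now let $\phi$ touch $g$ strictly from below at $y_0$. The complement of $U_j$ lies above the graph of $g_j$, and contains points which converge to $(y_0,g(y_0))$. So translates of the graph of $\phi$ touch $\Sigma^j$ from inside, at points converging to this one. Hence the graph of $\phi$ is $k$-convex at $y_0$, with $\sigma_k\ge f$. We have shown that $\p F$ is a viscosity solution of $\sigma_k(\kappa)=f(x)$.

\smallskip
\emph{Step 5: regularity.} Fix $y_0$. Add $C|y-y_0|^2$ and an affine function to $g$, to get a convex function $\bar g\ge0$ with $\bar g(y_0)=0$. The graph of $g$ is Lipschitz, and has $\sigma_1\ge0$ in the viscosity sense. So $\bar g$ is a supersolution of a uniformly elliptic Pucci inequality with bounded right side. By the weak Harnack inequality \cite{CC}, $\{\bar g>\Lambda t^2\}$ occupies an arbitrarily small fraction of $B_t(y_0)$ if $\Lambda$ is large. By convexity, $\bar g\le\Lambda t^2$ on $B_{t/2}(y_0)$. Thus $g\in C^{1,1}$.

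The equation now holds almost everywhere, with $\kappa$ in a compact subset of $\Gamma_k$. There $\sigma_k^{1/k}$ is concave and uniformly elliptic. The Evans--Krylov and Caffarelli theorems \cite{CC} show that $D^2g$ is H\"older continuous, and Schauder theory gives the stated regularity. By Step 2, $F$ is a cylinder over a set $\bar\Omega$ with $\Omega_-\subset\Omega\subset\Omega_+$. The hypersurface $\p\Omega$ is embedded and $k$-convex, and lies where $f$ was not modified. By the strict inequalities (1) and (2), it does not touch $\p\Omega_\pm$. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{round}.} If equality holds in (\ref{barrier}) on the whole of one sphere, that sphere is a solution. Otherwise, choose on each sphere a smooth function $\phi$ with no critical point on the set where equality holds. Move the sphere into the annulus by the normal distance $t\eta$, where $\eta=e^{K\phi}$. At $t=0$, the derivative of $\sigma_k-f$ is $\pm(c\Delta\eta+O(\eta))$, with the plus sign on the outer sphere. For large $K$ the bracket is positive on the equality set. So for small $t>0$ the two hypersurfaces satisfy the conditions of Theorem \ref{exist}. Take the outer boundary of the component of $\Omega$ which contains $B_{r_1}$. \qed

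\section{Some examples}

In this section $k\ge2$ and $n-k\ge6$. We first foliate the complement of a cone with $\sigma_k=0$ by strict barriers, as in \cite{BDG} for $k=1$. We then choose $f$ so that every solution must have a conical point.

Put $p=k+2$ and $q=n-k-3\ge3$. Write
\[
X=(x,y)\in\R^{p+1}\times\R^{q+1}=\R^{n+1},\qquad r=|X|,\qquad\omega=|y|^2/r^2 .
\]
Level sets of a function are oriented by its gradient.

\begin{lemm}\label{foliation}
There are $\gamma>0$, $\omega_0\in(0,1)$ and $m\in C^\infty[0,1]$ such that $m/(\omega_0-\omega)$ is smooth and positive, and the level sets of $r^\gamma m(\omega)$ in $\R^{n+1}\setminus\{0\}$ have the following properties. They satisfy $\sigma_k(\kappa)=r^{-k}F_0(\omega)$, where $F_0/(\omega_0-\omega)$ is smooth and positive. They are $k$-convex where $\omega<\omega_0$, and $(k-1)$-convex where $\omega=\omega_0$.
\end{lemm}

\begin{proof}
Let $\lambda(\xi)\in\R^{n-1}$ have $p$ entries $1$ and $q$ entries $-\xi$, and put $P_j=\sigma_j(\lambda(\xi))$. From $\sum_jP_jt^j=(1+t)^p(1-\xi t)^q$ we get
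\begin{align*}
(1+\xi)P_j'&=jP_j-(n-j)P_{j-1},\\
jP_j&=\big(p-j+1+(j-1-q)\xi\big)P_{j-1}-(n-j+1)\xi P_{j-2}.
\end{align*}
The set of $\xi\ge0$ with $\lambda(\xi)\in\Gamma_{k-1}$ is an interval $[0,\xi_1)$, and $\xi_1\le p/q$. On it, $R=P_k/P_{k-1}$ is decreasing by Newton's inequality, and
\begin{equation}\label{riccati}
\xi(1+\xi)R'=-(q+3)\xi+\big(3+(k-q)\xi\big)R-kR^2 .
\end{equation}
We have $R(0)=3/k$. By the recurrence, $P_{k-1}$ and $P_{k-2}$ have no common positive zero, and $P_k(\xi_1)<0$. So $R\to-\infty$ at $\xi_1$. Thus $R$ has one zero $\xi_0$, which is simple by (\ref{riccati}). Moreover
\begin{equation}\label{xi0}
\frac3{kq}\le\xi_0<\frac{1.55}k .
\end{equation}
For the lower bound, note that $\lambda(\xi)$ is an average of permutations of the vector $(1,\dots,1,-q\xi,0,\dots,0)$ with $p$ entries $1$. This vector lies in $\Gamma_k$ if $q\xi<3/k$. For the upper bound it suffices to take $q=3$, since further negative entries only decrease $\xi_0$. Then
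\[
\frac{P_k(\xi)}{P_k(0)}=1-k\xi+\frac{k(k-1)}4\xi^2-\frac{k(k-1)(k-2)}{60}\xi^3 .
\]
At $\xi=1.55/k$ this is less than $-0.01-0.4/k$.

Define $\xi_-<\xi_0<\xi_+$ by $4R(\xi_-)=9\xi_-$ and $4R(\xi_+)=-9$. Put
\[
V=\frac{9\xi-4R}{9+4R},\qquad\text{so that}\qquad\frac{\xi-V}{1+V}=\frac49R .
\]
By (\ref{riccati}),
\begin{equation}\label{key}
\tfrac49\big(\tfrac94+R\big)^2\big(\xi V'-\tfrac{18}5V\big)=a\xi+(0.6-b\xi)R+cR^2,
\end{equation}
where $a=q-2.85$, $b=k-q+2.6$ and $c=k+1.6$. We claim that the right side is positive on $(0,\xi_1)$. Put $Y=\sqrt{ac\xi}$.

\smallskip
\noindent Case (A): $\xi\le\xi_0$. Here $R\ge0$, and it suffices to show $b\xi-0.6<2Y$. As $k\xi<1.55$, we have $b\xi-0.6\le k\xi-0.6<\sqrt{0.6\,k\xi}\le2Y$.

\smallskip
\noindent Case (B): $\xi>\xi_0$. Here $R<0$, and it suffices to show $0.6-b\xi<2Y$. By (\ref{xi0}), $Y^2\ge3a/q\ge0.15$. This settles the case $b\ge0$. If $b<0$, then $q\ge5$, so $Y>1$. Also $-b<a$ and $a\xi\le k+2\le\frac{10}9c$. Hence $-b\xi\le1.1\,Y$, and the claim follows.

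\smallskip
By the claim, $\omega=V/(V+\xi^2)$ defines a diffeomorphism from $[\xi_-,\xi_+]$ onto $[0,1]$, with positive derivative. Let $\xi(\omega)$ be its inverse. The point $\xi_0$ corresponds to $\omega_0=1/(1+\xi_0)$. Consider the $O(p+1)\times O(q+1)$-invariant foliation of $\R^{n+1}\setminus\{0\}$ with normal field $(x,-\xi(\omega)y)$. Along its leaves
\[
r\frac{d\omega}{dr}=B(\omega):=2\Big(\frac1{1+\xi(\omega)}-\omega\Big).
\]
We have $B'<0$ and $B(\omega_0)=0$. With $\gamma=-B'(\omega_0)$, the equation $Bm'=-\gamma m$ has a solution $m$ of the required form. The leaves are the level sets of $r^\gamma m(\omega)$.

Write a leaf as $|x|=\phi(t)$, $t=|y|$. Then $\phi\phi'/t=\xi$ and $\phi'^2=V$. Its principal curvatures are
\[
\frac{(\lambda(\xi),-\eta)}{|(x,-\xi y)|},\qquad\eta=\frac{\phi\phi''}{1+V}.
\]
Along the leaf,
\[
t\frac{d\xi}{dt}=(1+V)\big(\eta-\tfrac49R\big),\qquad t\frac{dV}{dt}=\frac{2\eta(1+V)V}{\xi}.
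\]
Comparing the two, we obtain
\[
\eta=\vartheta R,\qquad\vartheta=\frac49\Big(1-\frac{2V}{\xi V'}\Big)^{-1}.
\]
By (\ref{key}), $\vartheta$ is smooth on $[\xi_-,\xi_+]$ and $\frac49\le\vartheta<1$. Finally $\sigma_k(\lambda,-\eta)=(1-\vartheta)P_{k-1}R$, and $(\lambda,-\eta)\in\Gamma_k$ exactly when $\eta<R$. The lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{counter}.}
\emph{Step 1: a singular solution near the origin.} Let $\chi$ be a smooth function with $\chi(0)=0$ and $\chi'(0)=1$. For small $r$ put
\[
\tilde\omega=\omega-\chi(r^k)\,\omega(1-\omega),\qquad\rho_1=r^\gamma m(\tilde\omega).
\]
The second fundamental form of the level sets of $\rho_1$, multiplied by $r$, is a smooth function of $X/r$ and $u=r^k$. So these level sets have $\sigma_k=u^{-1}F(\tilde\omega,u)$, where $F(\cdot,0)=F_0$. On $\{\rho_1=0\}$ we get $\sigma_k=g(r^k)$, where $g(u)=F(\omega_0,u)/u$ is smooth.

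On the cone $\{\omega=\omega_0\}$, an inward normal displacement $r^s$ with $s\ge1$ changes $\sigma_k$, to first order, by $Lr^s+Qr^s$. This is a positive multiple of $r^{s-k-1}$. Hence $g(0)>0$. For the same reason, adding $\epsilon u^i$ to $\chi$ changes $g$ by $\epsilon c_iu^{i-1}+O(u^i)$, with $c_i>0$. We choose the Taylor coefficients of $\chi$ successively and apply Borel's lemma, so that $g-g(0)$ vanishes to infinite order at $0$. Then $g(r^k)$ is a smooth positive function of $X$ near the origin.

In a small punctured ball $0<r\le2r_0$ the following hold.
\begin{itemize}
\item[(a)] On the level sets of $\rho_1$, the difference $\sigma_k-g(r^k)$ has the sign of $\rho_1$.
\item[(b)] Where $\rho_1\ge0$, the level sets are $k$-convex and $\p_r\rho_1>0$.
\end{itemize}
For $\tilde\omega$ away from $\omega_0$, these follow from Lemma \ref{foliation} by continuity. Near $\omega_0$, (a) follows from $F_0'(\omega_0)<0$. There the level sets are $(k-1)$-convex, so by (a) they are $k$-convex if $\rho_1\ge0$. Also $m'<0$ and $\p_r\tilde\omega<0$ there, which gives $\p_r\rho_1>0$.

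\smallskip
\emph{Step 2: closing the hypersurface.} Put $\rho_2=r-r_0$. For large $K$, the Hessians of $e^{K\rho_1}-1$ and $e^{K\rho_2}-1$ have eigenvalues in $\Gamma_{k+1}$ near the corner $\{\rho_1=\rho_2=0\}$. On $B_{2r_0}$, let $\rho$ be a regularized maximum of these two functions, with a very small regularization parameter. Near the corner its Hessian also has eigenvalues in $\Gamma_{k+1}$, since this cone is convex. So its level sets there are $k$-convex. Near the origin, $\rho$ has the same level sets as $\rho_1$.

Let $\Omega_0=\{\rho<0\}$. Then $\p\Omega_0\setminus\{0\}$ is smooth and $k$-convex, and $\p_r\rho>0$ on it. It follows that $\Omega_0$ is connected. Choose $\epsilon>0$ so small that $D\rho\ne0$ on $\{|\rho|\le\epsilon\}\setminus\{0\}$, and that on $\{0<\rho\le\epsilon\}$ the level sets are $k$-convex with $\p_r\rho>0$. The set $\mathcal K=\{\rho\le-\epsilon\}$ is a deformation retract of $\Omega_0$, so it is connected.

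The level sets $\{\rho=c\}$ with $0<c\le\epsilon$, followed by the dilates of $\{\rho=\epsilon\}$, foliate $\R^{n+1}\setminus\bar\Omega_0$ by closed $k$-convex hypersurfaces. Call these the outer leaves. Call the level sets with $-\epsilon\le c<0$ the inner leaves. Let $H(X)$ be the value of $\sigma_k$ at $X$ on the leaf through $X$, counting $\p\Omega_0\setminus\{0\}$ as a leaf.

\smallskip
\emph{Step 3: the function $f$.} Choose $r_1>0$ so that the closed $r_1$-neighborhood $\mathcal K'$ of $\mathcal K$ lies in $\Omega_0$. There is a positive $f\in C^\infty(\R^{n+1})$ with $f=o(|X|^{-k})$ at infinity and
\[
f<H\ \text{ on the outer leaves},\qquad f>H\ \text{ on the inner leaves},
\]
\[
f>\tbinom nkr_1^{-k}\ \text{ on }\mathcal K'.
\]
Indeed, by (a), the function $g(r^k)$ meets these requirements near the origin. Near the other points of $\p\Omega_0$, the function $H-\rho$ does. Near any other point, a constant does. A partition of unity combines these choices. Take a point $o\in\mathcal K$. With $o$ as center, (\ref{barrier}) holds strictly for $r_1$ and any large $r_2$.

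Suppose $M=\p\Omega$ is a closed embedded $k$-convex $C^2$ solution with $B_{r_1}(o)\subset\Omega$. No outer leaf can touch $M$ from outside, so $\Omega\subset\bar\Omega_0$. No ball of radius $r_1$ with center in $\mathcal K$ can touch $M$ from inside. As $\mathcal K$ is connected, this gives $\mathcal K\subset\Omega$. No inner leaf can touch $M$ from inside, so $\Omega_0\subset\Omega$. Hence $\bar\Omega=\bar\Omega_0$. But the tangent cone of $\p\Omega_0$ at $0$ is $\{\omega=\omega_0\}$, which is not a hyperplane. This contradiction proves the theorem, once $o$ is moved to the origin. \qed

\end{document}
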